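\documentclass[11pt,reqno]{amsart}
\usepackage{amssymb,amsmath,amsthm,hyperref}
\numberwithin{equation}{section}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{prop}[theorem]{Proposition}
\newtheorem{lem}[theorem]{Lemma}
\newtheorem{cor}[theorem]{Corollary}
\theoremstyle{definition}
\newtheorem{defn}[theorem]{Definition}
\newtheorem{remark}[theorem]{Remark}
\newcommand{\C}{\mathbb{C}}
\newcommand{\R}{\mathbb{R}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\fC}{\mathfrak{C}}
\newcommand{\cA}{\mathcal{A}}
\DeclareMathOperator{\Aut}{Aut}
\DeclareMathOperator{\Gal}{Gal}

\begin{document}

\title[Discrete algebraic correspondences]{A structure theorem\\ for discrete algebraic correspondences}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We prove that every discrete algebraic correspondence on a compact Riemann surface is assembled from finitely many Kleinian groups and holomorphic maps. More precisely, the locally compact group generated by the correspondence is the fundamental group of a finite graph of groups whose vertex groups are, modulo compact subgroups, trivial or finitely generated Kleinian. The pieces are joined either by finite branched coverings, or by power maps along loxodromic elements. Discreteness means that no sequence of nontrivial branches tends to the identity, together with a condition on irrationally neutral critical values. It follows that discrete correspondences are finitely presented, and that rational maps are the only non-elementary ones without discrete free subgroups. We also show that gluings by power maps cannot be avoided.
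\end{abstract}

\maketitle
\setcounter{tocdepth}{1}
\tableofcontents

\section{Introduction}

Fatou suggested that Kleinian groups and iterated rational maps belong to a single theory, that of discontinuous groups of algebraic substitutions \cite{Fat29}. Starting with the work of Bullett and Penrose \cite{BP94}, this theory has grown mostly through combination theorems, which build algebraic correspondences out of groups and maps. Luo, Lyubich, and Mukherjee \cite{LLM24} gave a general construction of this kind for generic (anti-)polynomials and large classes of Fuchsian and reflection groups.

In this paper we go in the opposite direction. We start with a discrete correspondence of arbitrary genus and bidegree, and take it apart. Our results are the following.
\begin{enumerate}
\item Kleinian groups and holomorphic maps are the only building blocks of discrete correspondences, and there are just two ways of joining them (Theorem~\ref{main_thm}).
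\item The Scott--Shalen finite presentation theorem and a Tits alternative hold for discrete correspondences (Corollaries~\ref{fp_cor} and~\ref{tits_cor}).
\item The second way of joining produces discrete correspondences that are neither Kleinian groups nor free combinations (Theorem~\ref{example_thm}).
\end{enumerate}

\subsection{Discrete correspondences}

Let $X$ be a compact connected Riemann surface. A \emph{correspondence} on $X$ is an algebraic curve $\fC\subset X\times X$, possibly reducible, with no horizontal or vertical component. Its \emph{critical values} are the critical values of the two projections from the normalization of $\fC$ to $X$. A \emph{branch} is a holomorphic map from a domain in $X$ to $X$ whose graph lies in a finite composition of copies of $\fC$ and $\fC^{-1}$.

\begin{defn}\label{discrete_def}
The correspondence $\fC$ is \emph{discrete} if
\begin{enumerate}
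\item[(D1)] no sequence of branches different from the identity converges uniformly to the identity on a disk, and
\item[(D2)] for each critical value $x$, the multipliers of the univalent branches fixing $x$ form a virtually cyclic (possibly finite) subgroup of $\C^*$.
\end{enumerate}
\end{defn}

Condition (D1) is the usual notion of local discreteness for pseudogroups (cf.\ \cite{Ghy93}). It implies (D2) except possibly at a critical value where the fixing branches form an infinite commutative group of formal rotations that is not linearizable (Lemma~\ref{germ_lem}). Even there, (D2) allows ordinary Cremer points.

For a finite set of M\"obius maps, Definition~\ref{discrete_def} says that the group they generate is Kleinian; i.e., discrete in $\mathrm{PSL}_2(\C)$. Condition (D1) holds whenever $\fC$ acts discontinuously on a dense open set. This is so for rational maps whose Fatou set is nonempty and contains no superattracting cycle or rotation domain, and for the matings of periodically repelling polynomials in \cite{LLM24}. These examples also satisfy (D2), since away from parabolic points their orbits are governed by the grand orbits of a single map.

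\subsection{The decomposition}

Fatou's groups of algebraic substitutions can be made into actual groups. Let $L$ be an algebraic closure of the field $\C(X)$. The automorphisms of $L$ over $\C$ that act on $\C(X)$ as substitution by a branch form a locally compact group $G=G(\fC)$; see Section~\ref{group_sec}. Each compact open subgroup $V\leq G$ defines a compact Riemann surface $X_V$, whose function field is the fixed field of $V$. If $V$ is normal in $G'\leq G$, then $G'/V$ acts faithfully on $X_V$. We call two correspondences \emph{equivalent} if an isomorphism over $\C$ of the fields $L$ identifies their groups. This allows for changing the dynamical plane by finite branched coverings.

\begin{theorem}\label{main_thm}
Let $\fC$ be a discrete correspondence. Then $G(\fC)$ acts on a tree, without inversions, with open stabilizers, and with finite quotient, so that the following hold.
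\begin{enumerate}
\item Each vertex stabilizer $G_v$ is either compact, or has a compact open normal subgroup $N_v$ such that $X_{N_v}$ is the Riemann sphere and $G_v/N_v$ is an infinite, finitely generated Kleinian group.
\item Suppose that the stabilizer of an edge $[v,v']$ is not compact. Then the spheres $X_{N_v}$ and $X_{N_{v'}}$ have coordinates $z,w\in L$ with
$$
w^a=z^b
$$
for coprime positive integers $a\neq b$. On each sphere the edge stabilizer acts as a virtually cyclic group that preserves $\{0,\infty\}$ and contains a loxodromic element.
\end{enumerate}
\end{theorem}

By Bass--Serre theory, $G(\fC)$ is the fundamental group of the quotient graph of groups. A compact vertex group represents a compact Riemann surface. A compact edge group represents another such surface, with finite holomorphic maps to the surfaces at its two ends (at a Kleinian end, to the quotient of the sphere by a finite subgroup). Thus, up to equivalence, $\fC$ is generated by finitely many Kleinian groups and holomorphic maps. The only relations are those inside the pieces and the identifications along the edges.

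For instance, a Kleinian group gives a single vertex. A rational map $f$ of degree at least two gives a compact vertex with one loop, whose two maps are the identity and $f$. The matings of \cite{LLM24} on the sphere are built from one edge, whose two maps are the uniformizing rational map and the quotient by an involution. We call an edge as in (2) a \emph{power gluing}.

\subsection{Consequences}

The \emph{orbit graph} of $x\in X$ has the grand orbit of $x$ as its vertex set, and distinct points are joined if they are related by $\fC$.

\begin{cor}\label{fp_cor}
If $\fC$ is discrete, then $G(\fC)$ is compactly presented. Thus there is $\ell$ such that, for all $x$ outside a countable set, the orbit graph of $x$ becomes simply connected when its cycles of length at most $\ell$ are filled in.
\end{cor}

\begin{cor}\label{tits_cor}
Suppose that $\fC$ is discrete, and that $G(\fC)$ is not compact and contains no discrete free subgroup of rank two. Then $\fC$ is equivalent to an elementary Kleinian group or to a single rational map.
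\end{cor}

The next result shows that alternative (2) of Theorem~\ref{main_thm} is needed.

\begin{theorem}\label{example_thm}
There is a discrete correspondence on $\widehat{\C}$ for which every tree as in Theorem~\ref{main_thm} has a power gluing.
\end{theorem}

\begin{remark}
1) For an antiholomorphic correspondence, or one on a surface with several components, the results apply to the holomorphic branches from a chosen component to itself. These are generated by a correspondence in the above sense.

2) We do not know whether (D2) can be dropped. Also, superattracting cycles and rotation domains violate (D1), so correspondences having them are outside the scope of the theorem. Finally, the theorem describes generators and relations. It does not assert the existence of Klein--Maskit fundamental domains.
\end{remark}

\subsection{Connections with known results}

Regular sets of general correspondences were studied in \cite{BP01}. Combination theorems appear in \cite{Bul00,MM23,LLM24,MV25,BLR26}, and the discreteness locus of the modular mating family is investigated in \cite{BL+26}. The classification of correspondences that realize matings is posed as a problem in \cite[\S 10]{LM25}. Luo, Mj, and Mukherjee \cite{LMM26} showed that, in the framework of circle coverings orbit equivalent to Fuchsian lattices, only genus zero lattices yield algebraic matings. In contrast, Theorem~\ref{main_thm} assumes no mating structure.

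Groups of field automorphisms have long been used to study modular correspondences \cite{Shi71}. Krishnamoorthy \cite{Kri18} attached a generic orbit graph and a locally compact group to a correspondence of curves, and our set-up is close to his. Unramified correspondences of hyperbolic curves were treated by Mochizuki \cite{Moc98}.

\subsection{Proof techniques}

The proof has four steps.
\begin{itemize}
\item Each critical point defines a wall in the generic orbit graph, namely the set of edges at which ramification changes. A subgroup that no wall separates in an essential way is compact, or Kleinian modulo a compact subgroup (Section~\ref{criterion_sec}). A similar principle is used to regularize birational actions in \cite{CC19}.
\item Walls are infinite when critical points are periodic or preperiodic, as happens at the cusps of Schwarz reflections. Discreteness makes their stabilizers virtually abelian of rank at most two, modulo compact subgroups (Section~\ref{local_sec}).
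\item Unless the stabilizer of a wall consists of M\"obius maps in some algebraic coordinate, it is not open, and Galois conjugates of the wall peel away from it. We use them, with Willis's scale function, to cut the wall into finite pieces (Section~\ref{cut_sec}). The passage from a separating half-line to a finite cut is reminiscent of \cite{Pap05}.
\item The remaining walls are nested up to finite cuts, by a version of Kropholler's corner argument \cite{Kro90} (Section~\ref{axes_sec}). This step plays the role of the algebraic torus theorem for discrete groups \cite{DS00}, and produces the power gluings.
\end{itemize}

\medskip
\noindent\textbf{Notation:}
\begin{itemize}
\item $G_y$ is the stabilizer in $G$ of an object $y$.
\item An element $g$ is \emph{unbounded} if $\langle g\rangle$ does not have compact closure.
\item For a set $A$ of vertices of a graph, $\delta A$ is the set of edges with exactly one endpoint in $A$. We call $A$ a \emph{finite cut} if $\delta A$ is finite.
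\item In Sections~\ref{group_sec}--\ref{proof_sec}, the correspondence $\fC$ is discrete and $G=G(\fC)$.
\end{itemize}

\section{The group of a correspondence}\label{group_sec}

\subsection{Fields and places}

Give $\Aut(L/\C)$ the topology of pointwise convergence, where $L$ is discrete. Its compact open subgroups are the groups $\Gal(L/E)$, where $E\subset L$ is the function field of a compact Riemann surface \cite[\S 6.3]{Shi71}. We put $F=\C(X)$ and $U=\Gal(L/F)$.

A \emph{place} is a proper valuation ring of $L$ containing $\C$. A place $q$ lies over a point $q_V$ of each $X_V$, and $V$ is transitive on the places over a given point. For $W\leq V$, the local degree of $X_W\to X_V$ at $q_W$ is the index of the stabilizer of $q$ in $W$ in its stabilizer in $V$.

For $g\in\Aut(L/\C)$, the set
$$
Z_g=\{(q_V,(g^{-1}q)_V): q \text{ is a place}\}\subset X_V\times X_V
$$
is an irreducible correspondence with normalization $X_{V\cap gVg^{-1}}$. This gives a bijection between double cosets $VgV$ and irreducible correspondences on $X_V$. The inverse of $Z_g$ is $Z_{g^{-1}}$, and $Z_g$ followed by $Z_{g'}$ is the union of the curves $Z_{gug'}$, $u\in V$.

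Take $V=U$, write $\fC=Z_{g_1}\cup\dots\cup Z_{g_k}$, and set
$$
G(\fC)=\langle U,g_1,\dots,g_k\rangle .
$$
This is a compactly generated open subgroup. The branches are the holomorphic maps with graph in some $Z_g$, $g\in G$. We define branches on $X_V$ in the same way for any compact open $V\leq G$. If $W\leq V$, then branches on $X_W$ and $X_V$ correspond under local inverses of $X_W\to X_V$. Hence (D1) holds on every $X_V$.

\begin{lem}\label{etale_lem}
Let $G'\leq G$ be open and noncompact, and let $V\leq G'$ be compact and open. Suppose that $X_{V\cap gVg^{-1}}\to X_V$ is unramified for all $g\in G'$; for instance, that $V$ is normal in $G'$. Then $X_V$ is the sphere, $V$ is normal in $G'$, and $G'/V$ is a Kleinian group.
\end{lem}

\begin{proof}
If $X_V$ is the sphere, then all these coverings have degree one. So $V$ is normal, and $G'/V$ is discrete by (D1).

Otherwise, the lifts of the curves $Z_g$, $g\in G'$, to the universal cover of $X_V$ form a group of conformal automorphisms of the plane or the disk. It contains the deck group, and it is discrete by (D1). The deck group is cocompact, so it has finite index. (In the case of the plane, the translations form a lattice preserved by all multipliers.) Thus there are only finitely many such curves, and $G'$ is compact, a contradiction.
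\end{proof}

\subsection{Labels and singular edges}

Let $G'\leq G$ be open. A \emph{marked graph} for $G'$ is a connected graph with a $G'$-action having finitely many orbits of edges and compact open edge stabilizers, together with compact open subgroups $N_y\leq G'$, indexed by the vertices, such that $N_{gy}=gN_yg^{-1}$.

If $G'$ is generated by a compact open subgroup $V$ and a finite set $S$, we obtain a marked graph on $G'/V$ by joining distinct cosets $gV$ and $gsV$ for $g\in G'$, $s\in S$, and setting $N_{gV}=gVg^{-1}$. We call it a \emph{coset graph}. We write $Y$ for the coset graph of $G$ defined by $U$ and $g_1,\dots,g_k$.

If an open subgroup $K\leq G'$ has a compact open normal subgroup $N$, we can \emph{cone off} $K$. This means adding the vertices $gK$, marked by $gNg^{-1}$, and the edges $\{gV,gK\}$. The result is again a marked graph.

For a place $q$, the \emph{$q$-label} of a vertex $y$ is the inertia group $N_y\cap G_q$. An edge is \emph{$q$-singular} if its endpoints have different $q$-labels.

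\begin{lem}\label{singular_lem}
In a marked graph for $G'$, the pairs $(q,e)$ with $e$ a $q$-singular edge form finitely many $G'$-orbits. In particular, $G'_q$ has finitely many orbits on the $q$-singular edges.
\end{lem}

\begin{proof}
Let $e=\{y,y'\}$ and $W=N_y\cap N_{y'}$. If $e$ is $q$-singular, then $q_W$ is a critical point of $X_W\to X_{N_y}$ or of $X_W\to X_{N_{y'}}$. Such places form finitely many $W$-orbits, and hence lie in finitely many orbits of the stabilizer of $e$.
\end{proof}

A place is \emph{critical} if it has a singular edge in $Y$. By the proof above, there are finitely many $G$-orbits of critical places, and each contains a place over a critical value of $\fC$.

\subsection{The scale}

The \emph{scale} of $h$ is
$$
\sigma(h)=\min_V\,[hVh^{-1}:hVh^{-1}\cap V],
$$
where $V$ runs over compact open subgroups. We use the following theorems of Willis \cite{Wil94,Wil01}, which hold in every totally disconnected locally compact group.
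\begin{enumerate}
\item[(W1)] $\sigma(h^n)=\sigma(h)^n$ for $n\geq1$.
\item[(W2)] $\sigma(h)=\sigma(h^{-1})=1$ if and only if $h$ normalizes a compact open subgroup.
\item[(W3)] Every compact open subgroup contains a compact open subgroup $V$ with $V=V_+V_-$, where $V_\pm=\bigcap_{n\geq0}h^{\pm n}Vh^{\mp n}$.
\end{enumerate}
If $V$ attains the minimum, then
\begin{equation}\label{convex_eqn}
h^{-n}Vh^n\cap h^nVh^{-n}\subset V\qquad (n\geq 1).
\end{equation}
Indeed, the left side has index at least $\sigma(h)^{2n}$ in $h^nVh^{-n}$ by (W1), while its subgroup $\bigcap_{|j|\leq n}h^jVh^{-j}$ has index at most $\sigma(h)^{2n}$.

\section{Local dynamics at a place}\label{local_sec}

\subsection{The group of germs}

Fix a place $q$, and a local coordinate $t\in F$ at $q_U$. We identify $L$ with a field of convergent Puiseux series in $t$, so that $q$ is given by the order of vanishing $\nu$. Elements of $G_q$ act continuously for $\nu$.

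\begin{lem}\label{uniformizer_lem}
\begin{enumerate}
\item The group $G_q$ preserves $\nu$.
\item There is $m\geq1$ such that, with $s=t^{1/m}$, each $g(s)$, $g\in G_q$, is an invertible holomorphic germ in $s$. These germs form a group $H_q$ under composition.
\item The subgroup $J_q=\{g\in G_q:g(s)=s\}$ is compact, open, and central in $G_q$.
\end{enumerate}
\end{lem}

\begin{proof}
1) Regard elements of $L$ as functions of $w=\log t$ on left half-planes. For $g\in G_q$, choose a logarithm
$$
\widetilde g(w)=\log g(t)=rw+c+O(e^{\varepsilon\operatorname{Re}w}),\qquad r=\nu(g(t))>0.
$$
Substitution of $\widetilde g$ is an automorphism of $L$. It agrees with $g$ on $F$, so it belongs to $G$. Substitution of $w+2\pi i$ also belongs to $G$. Hence all words in these two maps project to branches.

Suppose that $r\neq1$. After inverting $g$, we have $r>1$. Then $\widetilde g$ maps every far left half-plane into itself, and $|(\widetilde g^{-1})'|\leq\rho<1$ on such half-planes. So the maps
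$$
\phi_n(w)=\widetilde g^{\,-n}\bigl(\widetilde g^{\,n}(w)+2\pi i\bigr)
$$
are defined on a common half-plane, and $0<|\phi_n(w)-w|\leq2\pi\rho^n$. This contradicts (D1).

2) Attach the field $gF$ to the vertex $gU$ of $Y$, and attach to each edge the compositum of the fields at its ends. For an edge that is not $q$-singular, these three fields have the same value group. By part (1), Lemma~\ref{singular_lem}, and connectedness of $Y$, only finitely many value groups occur. Choose $m$ so that all of them lie in $\frac1m\Z$.

Inside the field of formal Puiseux series, the completion of each of these fields has a unique extension with value group $\frac1m\Z$. By uniqueness, the extension is the same for an edge and for its endpoints. Hence it equals $\C((s))$ for every vertex. So $G_q$ preserves $\C((s))$, and $g(s)$ is an algebraic power series of order one.

3) The group $J_q$ is the inertia group of $\C(s)$ at $q$, so it is compact and open. Its elements multiply each $s^{1/n}$ by a root of unity and fix $\C((s))$. Any $g\in G_q$ multiplies $s^{1/n}$ by a power series in $s$. These operations commute.
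\end{proof}

Elements of $H_q$, and their analytic continuations, project to branches under $t=s^m$. So (D1) applies to them. An element of $G_q$ is unbounded exactly when its germ has infinite order. Let $P_q\leq H_q$ be the subgroup of germs tangent to the identity.

\begin{lem}\label{germ_lem}
One of the following holds.
\begin{enumerate}
\item $P_q$ is isomorphic to $\Z$ or $\Z^2$, and has finite index in $H_q$.
\item $P_q$ is trivial, and $H_q$ is linearizable and virtually cyclic.
\item $H_q$ is not linearizable, and the multiplier embeds it in the unit circle.
\end{enumerate}
This uses only {\rm(D1)}. If $q$ is critical, then in case {\rm(3)} the group $H_q$ is virtually cyclic by {\rm(D2)}.
\end{lem}

\begin{proof}
Suppose that $P_q$ is nontrivial. Choose $f(s)=s+as^{k+1}+\cdots$ in $P_q$ with $a\neq0$ and $k$ minimal. The coefficient of $s^{k+1}$ is a homomorphism $b:P_q\to\C$. In an attracting Fatou coordinate $\zeta$ for $f$, each $g\in P_q$ has the form $\zeta+b(g)/a+o(1)$ as $\operatorname{Re}\zeta\to+\infty$ in a horizontal half-strip. As in \cite{Nak94}, the germs $f^{-n}gf^n$ therefore continue to this half-strip for large $n$, and converge there to $\zeta+b(g)/a$.

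By (D1) and a diagonal argument, there is no sequence $g_j\neq\mathrm{id}$ in $P_q$ with $b(g_j)\to0$. So $b$ is injective with discrete image. If $\lambda$ is the multiplier of an element of $H_q$, then multiplication by $\lambda^k$ preserves $b(P_q)$. This leaves finitely many possibilities for $\lambda$, and gives (1).

If $P_q$ is trivial, then the multiplier embeds $H_q$ in $\C^*$. If $H_q$ is linearizable, then its image is discrete by (D1), which gives (2). If some multiplier is off the unit circle, then a Koenigs coordinate linearizes the commutative group $H_q$. The remaining case is (3).

For the last claim we may assume that $q$ lies over a critical value. The group $H_q$ is commutative and contains $s\mapsto e^{2\pi i/m}s$. So an element with multiplier $\lambda$ descends to a univalent branch in $t$ with multiplier $\lambda^m$. Now apply (D2).
\end{proof}

\subsection{M\"obius elements}

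We call $h\in G$ a \emph{M\"obius element} if it is unbounded and normalizes a compact open subgroup. If a power of $h$ is M\"obius, then so is $h$, as one sees by intersecting finitely many conjugates of that subgroup.

\begin{lem}\label{lattice_lem}
If $P_q\cong\Z^2$, then the preimage of $P_q$ in $G_q$ is commutative, and every unbounded element of $G_q$ is M\"obius.
\end{lem}

\begin{proof}
Each $f\in P_q$ has a lift $\widehat f\in G_q$ that multiplies each $s^{1/n}$ by the principal root $(f(s)/s)^{1/n}$. These lifts commute, and $J_q$ is central. This gives the first claim.

An unbounded element has a power $\widehat fj$ with $f\neq\mathrm{id}$ and $j\in J_q$. Every open subgroup contains a power of $j$. So it suffices to show that $h=\widehat f$ is M\"obius.

A parabolic germ whose centralizer among germs tangent to the identity is not cyclic is the time-one map of a holomorphic vector field \cite{Eca75,Liv75}. Let $\zeta$ be a time coordinate for this field, so that $\zeta\sim cs^{-k}$. For large $R$, we can express $\log s$ as a holomorphic function of $\zeta$ on the sector
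$$
\Sigma=\{|\zeta|>R,\ -\pi<\arg\zeta<2\pi\}
$$
of the Riemann surface of the logarithm. Elements of $L$ become functions of $\zeta$ near infinity in $\Sigma$, and $(hy)(\zeta)=y(\zeta+1)$ in an upper half-plane.

Let $V\leq G$ attain the scale of $h$, and let $E$ be its fixed field. After increasing $R$, all $y\in E$ are meromorphic on $\Sigma$, since $E$ is finitely generated. Each has a finite or infinite limit at infinity. By \eqref{convex_eqn}, we have $E\subset(h^{-n}E)(h^nE)$. So, on $\{\operatorname{Im}\zeta>R\}$, each $y\in E$ is a rational expression in functions $y_i(\zeta-n)$ and $y_j(\zeta+n)$ with $y_i,y_j\in E$.

This expression is meromorphic on the whole strip $|\operatorname{Re}\zeta|<n-R$, because there $\zeta-n$ and $\zeta+n$ lie in the left and right half-planes of $\Sigma$. Letting $n\to\infty$, we see that $y$ extends from the upper half-plane to a meromorphic function on $\C$. By the identity theorem, this extension agrees with $y$ on $\Sigma$, which covers a punctured neighborhood of infinity. Hence $y$ is a rational function of $\zeta$.

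The compositum of the fields $h^nE$, $n\in\Z$, therefore embeds in $\C(\zeta)$. It is an $h$-invariant function field, and $h$ normalizes its Galois group.
\end{proof}

\subsection{Axes}

Let $h$ be a M\"obius element normalizing a compact open subgroup $V\leq G$. By Lemma~\ref{etale_lem}, $X_V$ is a sphere with a coordinate $z$ such that either $h(z)=\lambda z$ with $|\lambda|\neq1$, or $h(z)=z+1$. Accordingly, $h$ fixes the differential $\omega=dz/z$ or $\omega=dz$ of $L$.

An unbounded element fixes no nonconstant function, so the differentials that it fixes span at most one complex line. The line $\alpha=\C\omega$ thus depends only on $h$, and is the same for all nontrivial powers of $h$. We call it the \emph{axis} of $h$. We write $K_\alpha$ for its stabilizer in $G$, and $\Pi_\alpha$ for the set of places at which $\omega$ has a pole. Every place fixed by $h$ lies in $\Pi_\alpha$.

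\begin{lem}\label{axis_lem}
\begin{enumerate}
\item $V$ is normal in $K_\alpha$, and $K_\alpha/V$ is an elementary Kleinian group. Every unbounded element of $K_\alpha$ is M\"obius with axis $\alpha$.
\item If $\alpha\neq\beta$ are axes, then $K_\alpha\cap K_\beta$ is compact.
\item $\Pi_\alpha$ consists of one or two $V$-orbits. For $q\in\Pi_\alpha$, the group $K_\alpha\cap G_q$ is cocompact in $K_\alpha$ and has finite index in $G_q$.
\end{enumerate}
\end{lem}

\begin{proof}
1) Let $g\omega=c\omega$. If $\omega=dz$, then $g(z)=cz+c'$. If $\omega=dz/z$, then $c$ is rational by comparison of residues, and $g(z)=c'z^c$. In that case $g^2$ preserves the set of places where $z$ vanishes, which is one $V$-orbit. So some element of $Vg^2$ fixes such a place and multiplies its valuation by $c^2$. Lemma~\ref{uniformizer_lem} gives $c=\pm1$.

In both cases $K_\alpha$ preserves $\C(z)$. The group $K_\alpha/V$ is discrete and preserves $\{\infty\}$ or $\{0,\infty\}$. It is therefore finitely generated and virtually abelian. It multiplies $\omega$ by roots of unity; when $\omega=dz$, this is because it preserves its discrete group of translations. So each unbounded element of $K_\alpha$ has a power fixing $\omega$, and has axis $\alpha$.

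2) Otherwise the image of $K_\alpha\cap K_\beta$ in $K_\alpha/V$ is infinite, and contains an element of infinite order. A lift of it would have two axes.

3) The first claim is clear, and it implies cocompactness. So $K_\alpha\cap G_q$ contains an unbounded element $h'$. Its germ has multiplier off the unit circle, or has a nontrivial power in $P_q$. Thus we are in case (1) or (2) of Lemma~\ref{germ_lem}. If $H_q$ is virtually cyclic, then every noncompact open subgroup of $G_q$ has finite index. If $P_q\cong\Z^2$, then the preimage of $P_q$ commutes with a power of $h'$ by Lemma~\ref{lattice_lem}, and so lies in $K_\alpha$.
\end{proof}

\section{A criterion for being Kleinian}\label{criterion_sec}

\begin{defn}
A place $q$ is \emph{resolved} on an open subgroup $G'\leq G$ if, for some compact open $V\leq G$ and some compact set $C\subset G$, the function
$$
g\longmapsto gVg^{-1}\cap G_q
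$$
is constant on $G'\setminus G_qC$.
\end{defn}

The choice of $V$ is irrelevant. Indeed, as in Lemma~\ref{singular_lem}, the functions for $V$ and $V'$ differ only when $g^{-1}q$ lies in one of finitely many $(V\cap V')$-orbits, and this confines $g$ to a set of the form $G_qC$. Non-critical places are resolved on $G$. A place resolved on $G'$ is resolved on all open subgroups of $G'$. If $G'$ has a compact open normal subgroup, then all places are resolved on it. We now prove the converse.

\begin{prop}\label{criterion_prop}
Let $G'\leq G$ be open and compactly generated. If every place is resolved on $G'$, then $G'$ has a compact open normal subgroup.
\end{prop}

\begin{proof}
We may assume that $G'$ is not compact. Fix a compact open $V\leq G'$.

\smallskip\noindent\textbf{Step 1: Invariant inertia groups.}
If the orbit $G'q$ contains infinitely many $V$-orbits, then $G'\setminus G_qC$ is nonempty for every compact $C$. In this case let $I(q)$ be the constant value of $gVg^{-1}\cap G_q$ there, for large $C$. Otherwise let
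$$
I(q)=\bigcap_{g\in G'}(gVg^{-1}\cap G_q).
$$
In the latter case $G'$ is a finite union of sets $G'_qc_iV$. Since $J_q$ is central in $G_q$, the group $I(q)$ contains $J_q\cap\bigcap_ic_iVc_i^{-1}$.

In both cases $I(q)$ is open in $G_q$, lies in a $G'$-conjugate of $V$, and satisfies $I(gq)=gI(q)g^{-1}$ for $g\in G'$. Moreover,
\begin{equation}\label{almost_eqn}
I(q)=V\cap G_q\quad\text{outside finitely many $V$-orbits of places.}
\end{equation}
To see this, fix a coset graph on $G'/V$. Equality holds at places without singular edges. The other places form finitely many orbits $G'q$, by Lemma~\ref{singular_lem}. In such an orbit with infinitely many $V$-orbits, equality holds at $g^{-1}q$ whenever $g\notin G_qC$. The exceptions lie in $C^{-1}q$, which meets finitely many $V$-orbits.

\smallskip\noindent\textbf{Step 2: A compact normal subgroup.}
The set $\mathcal I=\bigcup_qI(q)$ is invariant under conjugation by $G'$. A compact open subgroup has finitely many $V$-conjugates. So, by \eqref{almost_eqn}, $\mathcal I$ is covered by finitely many compact open subgroups $W_1,\dots,W_r$.

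We use Dietzmann's rearrangement argument. For $x\in\mathcal I$, let $i(x)$ be the least $i$ with $x\in W_i$. Among the expressions $x_1\cdots x_n$ of a given element as a product of $n$ members of $\mathcal I$, choose one for which $(i(x_1),\dots,i(x_n))$ is lexicographically least. This sequence is nondecreasing, because $xx'=x'(x'^{-1}xx')$. Therefore $\langle\mathcal I\rangle\subset W_1\cdots W_r$, and its closure $N$ is a compact normal subgroup of $G'$.

\smallskip\noindent\textbf{Step 3: Removing the ramification.}
Put $V'=VN$. For every $q$, the subgroup $N\cap G_q$ has finite index in $V'\cap G_q$. The two are equal outside finitely many $V'$-orbits, by \eqref{almost_eqn} and because $X_V\to X_{V'}$ has finitely many critical points. Since $V'/N$ is profinite, there is an open normal subgroup $W$ of $V'$, containing $N$, with $W\cap G_q=N\cap G_q$ for all $q$. Then
$$
gWg^{-1}\cap G_q=N\cap G_q=W\cap G_q
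$$
for all $g\in G'$ and all $q$. So Lemma~\ref{etale_lem} applies to $W$.
\end{proof}

\section{Cutting walls into finite pieces}\label{cut_sec}

\subsection{Actions on trees}

An action of an open subgroup of $G$ on a tree is \emph{admissible} if it has no inversions, open stabilizers, and finite quotient, and each edge stabilizer is compact or contained in some $K_\alpha$. By Lemma~\ref{axis_lem}, such edge stabilizers are compactly generated and have compact open normal subgroups.

We recall three standard facts of Bass--Serre theory, for a compactly generated group acting with open stabilizers. Their proofs are the same as for finitely generated groups \cite{Ser80,DD89}.
\begin{enumerate}
\item[(T1)] There is an invariant subtree with finite quotient. A subgroup that fixes a vertex of the tree also fixes a vertex of the subtree.
\item[(T2)] If the quotient is finite and the edge stabilizers are compactly generated, then so are the vertex stabilizers.
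\item[(T3)] Suppose that a vertex stabilizer acts on another tree, in which each incident edge stabilizer fixes a vertex. Then the vertex can be equivariantly replaced by that tree, keeping the old edges and their stabilizers. The condition is automatic for compact edge stabilizers.
\end{enumerate}
We also use the structure tree theorem of Dicks and Dunwoody, which does not require local finiteness.

\begin{theorem}[{\cite[II.1 and Theorem~II.2.20]{DD89}}]\label{dd_thm}
Let a locally compact group act on a connected graph with compact open edge stabilizers, and let $n\geq1$. Then it acts without inversions on a tree $T$ with compact open edge stabilizers, and there is an equivariant map $\pi$ from the vertices of the graph to those of $T$ with the following property. Every set $A$ with $|\delta A|\leq n$ is a finite Boolean combination of preimages under $\pi$ of half-trees of $T$.
\end{theorem}

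The edges of the tree in \cite{DD89} are nested finite cuts of the graph, so their stabilizers are compact and open. Inversions are removed by subdividing.

\subsection{The cutting lemma}

In the next lemma, sets of edges are added modulo two.

\begin{lem}\label{cut_lem}
Consider a marked graph for $G'$, and let $h\in G'$ be unbounded and not M\"obius. Let $A$ be an $h$-invariant set of vertices such that $\delta A$ consists of finitely many $\langle h\rangle$-orbits. Then there is a finite cut $D$ with
$$
\delta A=\sum_{n\in\Z}h^n\,\delta D .
$$
In particular, two vertices separated by $A$ are separated by some $h^nD$.
\end{lem}

\begin{proof}
The group $\langle h\rangle$ is discrete and infinite, so it acts freely on edges, and the sum is locally finite. By (W2) we may assume that $\sigma=\sigma(h)>1$. Choose a finite connected subgraph $S$, containing an edge, such that $S\cap hS\neq\emptyset$ and $R=\bigcup_{n\in\Z}h^nS$ contains $\delta A$. Put $R_+=\bigcup_{n\geq0}h^nS$. By (W3), there is a compact open subgroup $V=V_+V_-$ of $G'$ fixing $S$ pointwise. Then $V_+$ fixes $R_+$ pointwise, and $V_-$ fixes each $h^{-n}S$, $n\geq0$, pointwise.

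\smallskip\noindent\textbf{Step 1: Moving half of the wall away.}
Let $e$ be an edge of $h^{-n}S$, $n\geq0$. Then $V_+e=Ve$. The size of this orbit is comparable to $[V:V\cap h^{-n}Vh^n]$. By (W1), there are constants $c,M>0$ with
$$
c\,\sigma^n\leq|V_+e|\leq M^n.
$$
For large $n$, the orbit $V_+e$ thus contains no edge of $R_+$. If it contains an edge of $h^{-m}S$ with $m\geq 0$, then $c\sigma^m\leq M^n$. Hence it contains only $O(n)$ edges of $R$.

It follows that the set of $u\in V_+$ for which $uh^{-n}S$ shares an edge with $R$ has normalized Haar measure $O(n\sigma^{-n})$. These bounds are summable. So there are $n_0$ and $u\in V_+$ such that, for $R_-=\bigcup_{n\geq n_0}h^{-n}S$, the graph $uR_-$ shares no edge with $R$. Being connected, $uR_-$ has all its vertices in $A$ or all in the complement. After exchanging $A$ with its complement if necessary, they lie in $A$.

\smallskip\noindent\textbf{Step 2: Half of the wall separates.}
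Let $B=\bigcup_{v\in V_+}vA$. Then $\delta B\subset V_+\delta A\subset V_+R$. The set $B$ contains all vertices of $V_+R_-$, so $\delta B$ has no edge there. On $R_+$, which is fixed by $V_+$, the sets $A$ and $B$ agree. The rest of $V_+R$ is finite. Therefore $\delta B$ differs from $\delta A\cap R_+$ by a finite set.

\smallskip\noindent\textbf{Step 3: Telescoping.}
By Step 2, the symmetric difference $D$ of $B$ and $hB$ is a finite cut. We have
$$
\sum_{n=-N}^{N-1}h^n\delta D=h^{-N}\delta B+h^N\delta B .
$$
As $N\to\infty$, the first term on the right converges edge by edge to $\delta A$, and the second to the empty set. This proves the formula. The last claim follows by counting crossings modulo two along a path.
\end{proof}

\begin{prop}\label{finite_prop}
Let $G'\leq G$ be open and compactly generated. Let $K_1,\dots,K_r$ be open subgroups of $G'$, each having a compact open normal subgroup. Then $G'$ has an admissible action on a tree, with compact edge stabilizers and with each $K_i$ fixing a vertex, such that every place fixed by no M\"obius element of $G'$ is resolved on all vertex stabilizers.
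\end{prop}

\begin{proof}
Take a coset graph of $G'$ with base vertex $o$, and cone off the groups $K_i$. Non-critical places, and places with no singular edge in this graph, are already resolved on $G'$. The remaining places of the statement form finitely many $G'$-orbits. Let $q$ be one of them. By Lemmas~\ref{germ_lem} and~\ref{lattice_lem}, either $G'_q$ is compact, or $H_q$ is virtually cyclic.

Partition the vertices according to their $q$-labels. By Lemma~\ref{singular_lem}, there are finitely many $G'_q$-orbits of classes, and the stabilizer in $G'_q$ of a class $A$ has finitely many orbits on $\delta A$. This stabilizer is open in $G'_q$, as it contains $J_q\cap G'$. If it is compact, then $A$ is a finite cut. Otherwise it contains an unbounded element generating a cocompact subgroup, and Lemma~\ref{cut_lem} applies. We obtain a finite family $\mathcal D_q$ of finite cuts such that vertices with different $q$-labels are separated by a member of $G'_q\mathcal D_q$.

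Do this for one $q$ in each orbit, and apply Theorem~\ref{dd_thm} with $n$ large enough for all these cuts. For each such $q$, we get a finite set $\mathcal E_q$ of edges of $T$ with the following property: if $y,y'$ have different $q$-labels, then the segment $[\pi y,\pi y']$ contains an edge of $G'_q\mathcal E_q$. By translation, the same holds throughout the orbits.

Let $v$ be a vertex of $T$. Call $g\in G'_v$ \emph{good} if $[v,\pi(go)]=g[v,\pi o]$ contains no edge of $G'_q\mathcal E_q$. All vertices $go$ with $g$ good have the same $q$-label. Since edge stabilizers of $T$ are compact, the elements that are not good lie in $G'_qC$ for a compact set $C$. So $q$ is resolved on $G'_v$. Finally, apply (T1).
\end{proof}

\section{Splitting along axes}\label{axes_sec}

We now treat the places not covered by Proposition~\ref{finite_prop}.

\begin{prop}\label{axes_prop}
The group $G$ has an admissible action on a tree such that, for each vertex stabilizer $G'$, every place fixed by a M\"obius element of $G'$ is resolved on $G'$.
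\end{prop}

\subsection{Walls and corners}

Let $\cA$ be the set of axes $\alpha$ for which $\Pi_\alpha$ contains a critical place. By parts (2) and (3) of Lemma~\ref{axis_lem}, a place is a pole of at most one axis. So $\cA$ consists of finitely many $G$-orbits. Cone off one group $K_\alpha$ from each orbit in $Y$. This gives a marked graph $\widehat Y$ with vertex set $G/U\sqcup\cA$.

For $\alpha\in\cA$ and vertices $y,y'\neq\alpha$, write $y\sim_\alpha y'$ if $y$ and $y'$ have the same $q$-label for every $q\in\Pi_\alpha$. Otherwise we say that $\alpha$ \emph{separates} them. The \emph{wall} of $\alpha$ is the set of edges, not incident to $\alpha$, whose endpoints it separates. A path that avoids $\alpha$ and its wall joins $\sim_\alpha$-equivalent vertices.

By Lemmas~\ref{singular_lem} and~\ref{axis_lem}(3), the wall of $\alpha$ consists of finitely many $K_\alpha$-orbits. So the pairs $(\alpha,e)$, with $e$ in the wall of $\alpha$, form finitely many $G$-orbits. As $G_e$ is compact and $K_\alpha$ is open, each edge lies in only finitely many walls.

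\begin{lem}\label{corner_lem}
For distinct $\alpha,\beta\in\cA$, put
$$
Q(\alpha,\beta)=\{y\neq\alpha,\beta:\ y\not\sim_\alpha\beta\ \text{ and }\ y\not\sim_\beta\alpha\}.
$$
There is $n$ such that $|\delta Q(\alpha,\beta)|\leq n$ for all $\alpha,\beta$.
\end{lem}

\begin{proof}
Let $e$ be an edge from $y\in Q(\alpha,\beta)$ to $y'\notin Q(\alpha,\beta)$. After exchanging $\alpha$ and $\beta$ if necessary, we have $y'\neq\alpha$ and $y'\sim_\alpha\beta$. So $e$ lies in the wall of $\alpha$. Up to the action of $G$, there are finitely many possibilities for $(\alpha,y,y')$.

For each of them, fix a path from $\alpha$ to $y$ whose interior vertices lie in $G/U$. This path avoids $\beta$, and $\beta$ separates its endpoints. So it contains an edge of the wall of $\beta$, which leaves finitely many possibilities for $\beta$.

Thus the triples $(\alpha,\beta,e)$ with $e\in\delta Q(\alpha,\beta)$ form finitely many $G$-orbits. The stabilizer $K_\alpha\cap K_\beta$ of the pair $(\alpha,\beta)$ is compact, so its orbits on edges are finite. The lemma follows.
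\end{proof}

\subsection{The tree of blocks}

\begin{proof}[Proof of Proposition~\ref{axes_prop}]
Apply Theorem~\ref{dd_thm} to $\widehat Y$ with $n$ as in Lemma~\ref{corner_lem}. Let $v$ be a vertex of an invariant subtree with finite quotient, so that $G_v$ is compactly generated by (T2). By (T3), it suffices to construct an admissible $G_v$-tree whose vertex stabilizers have the required property. Only critical places need attention, so the M\"obius elements in question have their axes in $\cA$.

Put $\cA_v=\cA\cap\pi^{-1}(v)$. If $\alpha\in\cA_v$, then $K_\alpha\leq G_v$. If $\alpha\in\cA\setminus\cA_v$, then $K_\alpha\cap G_v$ fixes an edge of $T$, so it is compact. Thus there is nothing to do if $\cA_v$ is empty. If $\cA_v=\{\alpha\}$, then $G_v=K_\alpha$, on which all places are resolved. We now assume that $|\cA_v|\geq2$.

\smallskip\noindent\textbf{Step 1: A connected graph on $\cA_v$.}
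The set $Q(\alpha,\beta)$ is a union of fibers of $\pi$, and does not contain $\alpha$. So it misses $\cA_v$ if $\alpha,\beta\in\cA_v$. In other words:
\begin{equation}\label{three_eqn}
\text{of three distinct elements of $\cA_v$, at most one separates the other two.}
\end{equation}
For distinct $\alpha,\beta\in\cA_v$, let $S(\alpha,\beta)$ be the set of elements of $\cA_v$ that separate them. This set is finite, because the wall of each such element meets a fixed path from $\alpha$ to $\beta$ with interior vertices in $G/U$. Let $\Delta$ be the graph on $\cA_v$ in which $\alpha,\beta$ are adjacent when $S(\alpha,\beta)=\emptyset$.

Suppose that $\gamma\in S(\alpha,\beta)$ and $\eta\in S(\alpha,\gamma)$. By \eqref{three_eqn}, $\eta\neq\beta$ and $\alpha\sim_\gamma\eta$. So $\gamma$ separates $\eta$ from $\beta$. Applying \eqref{three_eqn} again gives $\gamma\sim_\eta\beta$, and hence $\eta\in S(\alpha,\beta)$. Thus $S(\alpha,\gamma)$, and likewise $S(\gamma,\beta)$, is a proper subset of $S(\alpha,\beta)$. By induction, $\Delta$ is connected.

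\smallskip\noindent\textbf{Step 2: The tree.}
A \emph{block} of $\Delta$ is a maximal connected subgraph without a cut vertex of its own. The incidence graph of the vertices and the blocks of $\Delta$ is a bipartite tree, on which $G_v$ acts. The stabilizer of a block contains $K_\alpha\cap K_\beta$ for any of its edges $\{\alpha,\beta\}$, so it is open. Each edge stabilizer of the tree is an open subgroup of some $K_\alpha$. By (T1), we obtain an admissible action.

\smallskip\noindent\textbf{Step 3: The vertex stabilizers.}
All places are resolved on the groups $K_\alpha$. Let $G'$ be the stabilizer in $G_v$ of a block $B$. Let $q$ be a critical place fixed by a M\"obius element of $G'$, with axis $\alpha\in\cA_v$. If $\alpha\notin B$, then $K_\alpha\cap G'$ fixes the path from $\alpha$ to $B$ in the tree. This path contains another axis, so $K_\alpha\cap G'$ is compact, a contradiction. Hence $\alpha\in B$.

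The graph $B\setminus\{\alpha\}$ is connected, so its vertices are $\sim_\alpha$-equivalent. They therefore have a common $q$-label $I$. Fix a path $p$ in $\widehat Y$ from $\alpha$ to the vertex $U$, all of whose other vertices lie in $G/U$. For $g\in G'\setminus K_\alpha$, the path $gp$ avoids $\alpha$, and joins $g\alpha\in B\setminus\{\alpha\}$ to $gU$. So $gU$ has $q$-label $I$ unless $gp$ meets the wall of $\alpha$.

The wall consists of finitely many $K_\alpha$-orbits, and edge stabilizers are compact. Hence all exceptional $g$ lie in $K_\alpha C$ for a compact set $C$. By Lemma~\ref{axis_lem}(3), we have $K_\alpha C\subset G_qC'$ for a compact set $C'$. So $q$ is resolved on $G'$.
\end{proof}

\section{Proofs of the structure theorem and its corollaries}\label{proof_sec}

\begin{proof}[Proof of Theorem~\ref{main_thm}]
Start with the tree of Proposition~\ref{axes_prop}. Its vertex stabilizers are compactly generated by (T2). Apply Proposition~\ref{finite_prop} to one stabilizer from each orbit of vertices, taking for the $K_i$ representatives of the incident edge stabilizers. By (T3), we obtain an admissible action of $G$ for which every place is resolved on every vertex stabilizer. By (T2) and Proposition~\ref{criterion_prop}, each $G_v$ has a compact open normal subgroup $N_v$. Choose these subgroups equivariantly.

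Now collapse every edge $[v,v']$ with $N_v=N_{v'}$. The stabilizer of a collapsed subtree contains and normalizes the common group $N_v$. So we may assume that $N_v\neq N_{v'}$ for all adjacent vertices. Statement (1) follows from (T2) and Lemma~\ref{etale_lem}.

Let $[v,v']$ have noncompact stabilizer. This stabilizer lies in some $K_\alpha$, and contains a M\"obius element $h$ with axis $\alpha$. The element $h$ normalizes both $N_v$ and $N_{v'}$. So there are coordinates $z,w$ on the two spheres such that $\alpha$ is spanned by $dz$ or $dz/z$, and also by $dw$ or $dw/w$.

A logarithmic differential has nonzero residues, so it is not exact. If $dw$ is proportional to $dz$, then $\C(w)=\C(z)$, contrary to $N_v\neq N_{v'}$. Hence $dw/w=r\,dz/z$. Here $r$ is rational, and $r\neq\pm1$ because $\C(w)\neq\C(z)$. After rescaling and possibly inverting $w$, we get $w^a=z^b$ with $b/a=|r|$. The edge stabilizer preserves $\alpha$, so it acts on each sphere as a discrete group preserving $\{0,\infty\}$. This proves (2).
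\end{proof}

\begin{proof}[Proof of Corollary~\ref{fp_cor}]
Finitely generated Kleinian groups are finitely presented, by Selberg's lemma and the theorem of Scott and Shalen \cite{Sco73}. So the vertex groups in Theorem~\ref{main_thm} are compactly presented. The edge groups are compactly generated. Hence the Bass--Serre presentation shows that $G$ is compactly presented. Equivalently, $Y$ becomes simply connected when its cycles of some bounded length are filled in \cite[Chapter~8]{CH16}.

For a place $q$ over $x$, the map $gU\mapsto(g^{-1}q)_U$ sends $Y$ onto the orbit graph of $x$. Two distinct cosets have the same image for only finitely many $x$. As $G/U$ is countable, the map is an isomorphism for $x$ outside a countable set.
\end{proof}

\begin{proof}[Proof of Corollary~\ref{tits_cor}]
Suppose first that $G$ has a compact open normal subgroup. By Lemma~\ref{etale_lem}, $\fC$ is equivalent to a Kleinian group. This group is elementary, since a free subgroup of it would lift to a discrete free subgroup of $G$. So assume that $G$ has no compact open normal subgroup. In particular, $G\neq K_\alpha$ for every axis $\alpha$.

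Consider the tree constructed above. No free group of rank two in $G$ acts freely on it, since such a group would be discrete. By the standard classification of actions on trees, $G$ fixes a vertex, preserves a line, or fixes an end. The first case is excluded by our assumption. In the second case, the stabilizer of an edge of the line is normal in $G$. It is therefore noncompact, and all its unbounded elements have the same axis $\alpha$. This gives $G=K_\alpha$, which is also excluded.

So $G$ fixes an end. Translation towards this end is a homomorphism $G\to\Z$. It is nontrivial, because $G$ is compactly generated and fixes no vertex. Let $h$ map to the positive generator of its image, and let $e$ be an edge of the line translated by $h$. Then
$$
G_e\leq hG_eh^{-1}\qquad\text{and}\qquad G=\langle G_e,h\rangle .
$$
If $G_e\leq K_\alpha$ is noncompact, then $K_\alpha\cap K_{h\alpha}$ is noncompact, so $h\alpha=\alpha$ and $G=K_\alpha$. Hence $G_e$ is compact. Its fixed field $E$ satisfies $hE\subset E$, so $Z_h$ is the graph of a holomorphic self-map $f$ of $X_{G_e}$, and $\fC$ is equivalent to this graph. Since $G_e$ is not normal, $\deg f\geq2$. So the genus is at most one. Genus one is excluded by Lemma~\ref{etale_lem}.
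\end{proof}

\section{Gluing Fuchsian groups by a power map}\label{example_sec}

\subsection{Construction}

Fix a small $\varepsilon>0$. Let $C\subset\widehat{\C}$ be the closed double sector of half-angle $\varepsilon$ about the real axis, including $0$ and $\infty$. For $\lambda>1$, we choose two groups.

Let $\Gamma_1'\leq\mathrm{PGL}_2(\R)$ be the orbifold group of a hyperbolic one-holed torus with mirror boundary of length $\log\lambda$. We let it act by M\"obius maps, normalized so that the stabilizer of $\{0,\infty\}$ is the boundary group $B_1=\{z\mapsto\pm\lambda^nz\}$. Let $\Gamma_2\leq\mathrm{PSL}_2(\R)$ be a closed surface group in which the stabilizer of $\{0,\infty\}$ is $B_2=\{w\mapsto\lambda^{2n}w\}$, and represents a simple closed geodesic.

By the collar lemma, if $\lambda$ is close to $1$, then every element of $\Gamma_1'\setminus B_1$ or $\Gamma_2\setminus B_2$ maps $\widehat{\C}\setminus C$ into $C$. Let $\Gamma_1$ be the conjugate of $\Gamma_1'$ by rotation through $\pi/4$. We relate the two spheres by $w=z^2$. Let $\fC$ be the correspondence on the $w$-sphere formed by the graphs of generators of $\Gamma_2$, and the curves $\{(z^2,\gamma(z)^2)\}$ for generators $\gamma$ of $\Gamma_1$.

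\subsection{Discreteness and indecomposability}

\begin{proof}[Proof of Theorem~\ref{example_thm}]
\textbf{Step 1: Ping-pong.}
In the $w$-sphere, let $S_1$ be the closed sector of half-angle $2\varepsilon$ about the positive imaginary axis, and let $S_2=C$. Let $S_1',S_2'$ be their preimages in the $z$-sphere, so that $S_1'=e^{i\pi/4}C$.

Call the maps $w\mapsto\gamma(\pm\sqrt w)^2$, $\gamma\in\Gamma_1\setminus B_1$, letters of type $1$. Call the elements of $\Gamma_2\setminus B_2$ letters of type $2$. A letter of type $i$ maps the complement of $S_i$ into $S_i$, and $S_1\cap S_2=\{0,\infty\}$. Off a countable set, every branch is locally an element of $B_2$ or an alternating word in the letters.

Let $O_2$ be the complement of the union of $\Gamma_2S_1$ and the limit circle of $\Gamma_2$. It is open and $\Gamma_2$-invariant. An alternating word containing a letter of type $1$ sends points of $O_2$ into $\Gamma_2S_1$. So a branch taking a disk in $O_2$ into $O_2$ belongs to $\Gamma_2$. Similarly, let $O_1$ be the complement in the $z$-sphere of the union of $\Gamma_1S_2'$ and the limit circle of $\Gamma_1$. A branch taking a disk in $O_1$ into $O_1$ belongs to $\Gamma_1$.

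\smallskip\noindent\textbf{Step 2: Discreteness.}
Call a point of either sphere \emph{bad} if (D1) fails on a disk around it. The set of bad points is open. It is invariant under univalent branches, and under squaring and square roots in $\C^*$. By Step 1, it misses the closures of $O_1$ and $O_2$.

Away from the respective limit circles, the distinct translates of the sectors making up $S_1$ and $S_2'$ are disjoint and locally finite. Hence a connected open set of bad points lies in a single $\Gamma_2$-translate of the interior of $S_1$, or in a single $\Gamma_1$-translate of one of the four open sectors of $S_2'$.

Suppose that there is a disk of bad points in the $w$-sphere. Move it into $S_1$ by an element of $\Gamma_2$, and take a square root. Move the result into $S_2'$ by an element of $\Gamma_1$, and square. Continue in this way indefinitely. All these maps are univalent on the disk. After the first step, the group elements used lie outside $B_1$ and $B_2$, since they take the image of the disk from one family of sectors to the other.

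Enlarge each of our sectors to one with the same bisector, of half-angle $\pi/8$ in the $w$-sphere and $\pi/16$ in the $z$-sphere. Give the enlarged sectors their hyperbolic metrics. Squaring and square roots are isometries between them. The inverse of each group element used after the first step maps an entire enlarged sector into a sector of half-angle $\varepsilon$. It therefore multiplies lengths in these metrics by at most $O(\varepsilon)$. For small $\varepsilon$, the derivatives of our compositions tend to infinity in these metrics. This contradicts the Schwarz lemma, and proves (D1).

The only critical values of $\fC$ are $0$ and $\infty$. Both are fixed by $w\mapsto\lambda^2w$, so (D2) follows from (D1) by Lemma~\ref{germ_lem}.

\smallskip\noindent\textbf{Step 3: A power gluing is needed.}
Let $G_1$ and $G_2$ be the groups of all extensions to $L$ of the actions of $\Gamma_1$ on $\C(z)$ and of $\Gamma_2$ on $\C(w)$. They generate $G(\fC)$, and their intersection is noncompact.

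Suppose that a tree as in Theorem~\ref{main_thm} has only compact edge stabilizers. Each $\Gamma_i$ is one-ended, so each $G_i$ fixes a vertex. The two vertices coincide, as $G_1\cap G_2$ fixes no edge. Hence $G(\fC)$ fixes a vertex, and preserves a function field $E$.

The surface with function field $E\cdot\C(z)$ maps $G_1$-equivariantly to the $z$-sphere and to the surface of $E$. The critical points of these two maps project to a finite $\Gamma_1$-invariant subset of the sphere, which must be empty. So the first map is an unramified covering of the sphere, and has degree one. The second is then an unramified map from the sphere, and also has degree one. Thus $E=\C(z)$. The same argument with $G_2$ gives $E=\C(z^2)$, a contradiction.
\end{proof}

\end{document}
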